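\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb T^3}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\bS}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{\bf Global weak solutions and decay for three-dimensional compressible viscoelastic flows with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global weak solutions of the three-dimensional compressible viscoelastic equations on the torus for arbitrary data of finite energy. Vacuum is allowed, there is no stress diffusion, and the pressure is $a\rho^\gamma$ with $\gamma>3$. The result covers the Giesekus, Phan-Thien--Tanner and FENE-P models, for which we also prove exponential convergence to equilibrium. It also covers the Hookean system if creep, or saturation of the stress, sets in beyond an arbitrarily large strain. The proof uses neither the effective viscous flux nor an $L^2$ bound for the stress. Compactness comes from a renormalized local energy inequality, integrated along particle paths.
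\end{abstract}

\section{Introduction}

This paper deals with the equations of a compressible viscoelastic fluid,
\begin{subequations}\label{sys}
\begin{gather}
\rho_t+\dv(\rho u)=0,\label{sysa}\\
(\rho u)_t+\dv(\rho u\otimes u)-\mu\Delta u-(\lambda+\mu)\nabla\dv u+\nabla P(\rho)=\dv(\rho K(F)),\label{sysb}\\
F_t+u\cdot\nabla F=\nabla u\,F-R(F),\label{sysc}
\end{gather}
\end{subequations}
for $(t,x)\in[0,\infty)\times\T$, where $\T=\mathbb R^3/\mathbb Z^3$. The unknowns are the density $\rho\ge0$, the velocity $u$, and the elastic deformation gradient $F$, which takes values in a connected open set $\OO\subset\mathbb R^{3\times3}$. The viscosities are constants with $\mu>0$ and $2\mu+3\lambda\ge0$. The pressure is $P(\rho)=a\rho^\gamma$ with $a>0$, and we put $H=P/(\gamma-1)$.

The elastic energy $W:\OO\to[0,\infty)$ and the relaxation term $R:\OO\to\mathbb R^{3\times3}$ are smooth, and the sets $\{W\le k\}$ are compact. The Kirchhoff stress and the dissipation rate are
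\[
K(F)=W'(F)F^T,\qquad D(F)=W'(F):R(F).
\]
We assume that $D\ge0$ and that one of the following conditions holds.
\begin{itemize}
\item[(A)] $(W+|K|)^2\le C(1+W)^{2-s}(1+D)$ for some $s\le2$ with $(s-1)(1-\frac1\gamma)>\frac13$.
\item[(B)] $R=0$ and $K$ is bounded.
\end{itemize}
No convexity of $W$ is required. The main examples are as follows. In them $B=FF^T$, the constants $\alpha,k_0,\ell,M$ are positive, and $\gamma>3$.
\begin{enumerate}
\item \emph{Giesekus.} Here $\OO=\{\det F>0\}$ and $W=\frac\alpha2(\tr B-3-\log\det B)$, so that $K=\alpha(B-I)$. The relaxation is $R=k_0(I+c_0(B-I))(F-F^{-T})$ with $0<c_0<1$.
\item \emph{Phan-Thien--Tanner.} The energy is the same, and $R=k_0f(\tr B)(F-F^{-T})$. Either $f(z)=e^{c_0(z-3)}$ with $c_0>0$, or $f(z)=1+c_0(z-3)$ with $0<c_0<\frac13$.
\item \emph{FENE-P.} Here $\OO=\{\det F>0,\ \tr B<\ell\}$ and $R=k_0W'$, where $W$ equals $-\frac\alpha2(\ell\log(1-\tr B/\ell)+\log\det B)$ plus the constant that makes $\min W=0$.
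\item \emph{Hookean elasticity with creep.} Here $\OO=\mathbb R^{3\times3}$, $W=\frac\alpha2|F|^2$ and $R=f(|F|)F$. The smooth function $f\ge0$ vanishes on $[0,M]$ and equals $k_0z$ for large $z$.
\item \emph{Hookean elasticity with saturation.} Here $\OO=\mathbb R^{3\times3}$, $R=0$ and $W=f(|F|^2)$. The smooth increasing function $f$ equals $\alpha z/2$ on $[0,M]$ and $k_0\log z$ for large $z$.
\end{enumerate}
In Examples 1 and 2 one has $D\ge c\sum_i(b_i-1)^2(1+b_i^{-1})$, where $b_i$ are the eigenvalues of $B$. In Example 3 one has $D=k_0|W'|^2\ge c(\ell-\tr B)^{-2}+c|F^{-1}|^2-C$, and $W$ is a uniformly convex function of $B$. Hence these three models satisfy (A) with $s=2$, together with
\begin{equation}\label{coer}
W+|K|^2\le CD.
\end{equation}
Example 4 satisfies (A) with $s=\frac32$, and Example 5 satisfies (B).

We prescribe $(\rho,\rho u,F)|_{t=0}=(\rho_0,\rho_0u_0,F_0)$. The data are measurable, $F_0$ takes values in $\OO$, and we assume only that
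\begin{equation}\label{data}
\rho_0\ge0,\qquad \int\rho_0>0,\qquad \mathsf E_0:=\int\Big(\frac12\rho_0|u_0|^2+H(\rho_0)+\rho_0W(F_0)\Big)<\infty .
\end{equation}

For incompressible Hookean flows, global solutions are known near equilibrium, both classical \cite{LLZ,LeLZ} and weak \cite{HL,WXY}. For large data, Lions and Masmoudi \cite{LM} treated the corotational Oldroyd model. Masmoudi treated the incompressible versions of Examples 1--3 \cite{M1} and the FENE dumbbell model \cite{M2}. A detailed theory of the incompressible Giesekus model is given in \cite{BLM}. These large-data results rest on an $L^2$ bound for the elastic stress.

For the compressible Hookean system, where $W=\frac\alpha2|F|^2$ and $R=0$, small global solutions were obtained in \cite{HW1,QZ}. Hu and Wu \cite{HWu} proved global existence for small $H^2$ data and found the optimal decay rates. The existence of weak solutions with large data is recorded as an open question in \cite{HW2}. Finite-energy solutions with large data have been constructed when the elastic variable diffuses in space \cite{BLS,BS,BFM}, and when the elastic stress is a multiple of the identity \cite{LP}. Non-unique distributional solutions of hyper-viscous models were recently built in \cite{LQZZ}. Without elasticity one has the theory of Lions and Feireisl \cite{L,FNP}, recently extended to $\gamma>\frac43$ in \cite{HPZ}. We know of no counterpart of Masmoudi's theorems for compressible fluids.

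Our aim is to supply one. Two obstacles appear when compressibility and elasticity are combined. First, the effective viscous flux contains a singular integral of $\rho K(F)$, which has no sign, so the monotonicity argument for the density is lost. Second, the estimates put neither $P(\rho)$ nor $\rho K(F)$ in $L^2$. The product of the limiting stress with $\nabla u$ is therefore not known to be integrable, and the incompressible argument is lost as well.

We use instead the local balance of total energy, whose flux is integrable when $\gamma>3$. We average it over a ball of radius $r$, in the frame of the centre of mass of that ball. The resulting commutator is controlled by a power of the averaged energy itself, so it can be handled after renormalization. As $r\to0$ we obtain an inequality for the internal energy along almost every particle path. In this inequality the oscillation of $\nabla u$ appears as a dissipation. A Gronwall argument on each path then excludes oscillations of $\rho$ and $F$ at the same time.

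Several ingredients have precedents. Transport of defect measures is the method of \cite{L,LM,M1}, and evolution equations for Young measures are used in \cite{PS}. Bresch and Burtea \cite{BB} replaced the effective flux by an energy argument for the anisotropic compressible Stokes system. Our averaging is related to \cite{DL,DR}, and the pointwise identification of the stress power is in the spirit of \cite{Mu}.

\begin{definition}\label{def}
A triple $(\rho,u,F)$ is a \emph{global finite-energy weak solution} if the following hold for every $T>0$.

(i) We have $0\le\rho\in C([0,T];L^1)\cap L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1)$ and $\rho u\in C_w([0,T];L^{3/2})$. The function $F$ is measurable with values in $\OO$, and $\rho K(F)$ is integrable. Equations \eqref{sysa} and \eqref{sysb} hold in distributions with the given data.

(ii) For every $\phi\in C^1_c(\OO)$, in distributions and with initial value $\rho_0\phi(F_0)$,
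\begin{equation}\label{renF}
(\rho\phi(F))_t+\dv(\rho\phi(F)u)=\rho\,\phi'(F):(\nabla u\,F-R(F)).
\end{equation}

(iii) For almost every $t>0$,
\begin{equation}\label{EI}
\int\Big(\frac12\rho|u|^2+H(\rho)+\rho W(F)\Big)(t)+\int_0^t\!\!\int\big(\mu|\nabla u|^2+(\lambda+\mu)(\dv u)^2+\rho D(F)\big)\le\mathsf E_0 .
\end{equation}
\end{definition}

We can now state the main result.

\begin{theorem}\label{main}
Let $\gamma>3$ and assume (A) or (B). For all data satisfying \eqref{data}, system \eqref{sys} has a global finite-energy weak solution. Along almost every particle path (see Section 4.1), $F$ stays in $\OO$ and solves \eqref{sysc} as an ordinary differential equation. In Examples 1--3, \eqref{renF} also holds with $\phi(F)=F$.

Moreover, suppose that (A) and \eqref{coer} hold, as they do in Examples 1--3. Put $\rho_\infty=\int\rho_0$ and $u_\infty=\rho_\infty^{-1}\int\rho_0u_0$. Then there are constants $C,c>0$, depending on the data, such that for almost every $t>0$
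\begin{equation}\label{decay}
\int\big(\rho|u-u_\infty|^2+|\rho-\rho_\infty|^2+|\rho-\rho_\infty|^\gamma+\rho W(F)\big)(t)\le Ce^{-ct}.
\end{equation}
\end{theorem}

\begin{remark}
The range $\gamma>3$ contains Tait's law for liquids, where $\gamma\approx7$, but not the exponents of gases. The theorem does not cover the unmodified Hookean system, or the linear relaxation of the Oldroyd-B model. Examples 4 and 5 coincide with the Hookean system on $\{|F|\le M\}$, where $M$ is arbitrary. See also Remark \ref{hooke}.
\end{remark}

\noindent{\bf Notations.} We write $Q_T=(0,T)\times\T$ and $L^kL^m=L^k(0,T;L^m(\T))$. The symbols $\int$ and $\iint$ denote integrals over $\T$ and $Q_T$. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$ and $(\dv\sigma)_i=\partial_j\sigma_{ij}$. The operator $\Delta^{-1}$ annihilates constants. We set $\bS(G)=\mu G+(\lambda+\mu)(\tr G)I$, so that $\bS(G):G\ge\mu|G|^2$. Let $j(x)=c\exp(-1/(1-|x|^2))$ be the standard mollifier on the unit ball, and put $j_r=r^{-3}j(\cdot/r)$ and $J_rf=j_r*f$. Note that
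\begin{equation}\label{ker}
|\nabla j|\le C_m\,j^m\qquad\text{for every }m\in(0,1).
\end{equation}
Finally, $\chi:[0,\infty)\to[0,1]$ is a smooth function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

\medskip
Section 2 constructs approximate solutions and proves the a priori estimates. Section 3 derives the energy inequality for their weak limits. Section 4 proves strong convergence and completes the existence proof. Section 5 proves \eqref{decay}.

\section{Approximate solutions}

\subsection{Reformulation}

Put $\kappa=1$ in case (A). In case (B) put $\kappa=0$ and $s=2$. In both cases
\begin{gather}
|K||G|\le D+C(1+|G|^2)(1+W)\qquad\text{for all matrices }G,\label{str1}\\
\kappa W+|K|\le C(1+\kappa W)^{1-\frac s2}(1+D)^{\frac12}\le C(1+D)^{\frac1s}.\label{str2}
\end{gather}
If $F'=G(t)F-R(F)$, then $\frac d{dt}W(F)=K:G-D$. By \eqref{str1}, the solution exists on $[0,T]$ whenever $G\in L^2(0,T)$. It stays in a compact subset of $\OO$ determined by $T$ and by bounds for $W(F(0))$ and $\|G\|_{L^2}$.

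We introduce
\begin{gather*}
e=H(\rho)+\kappa\rho W(F),\qquad \sigma_1=\kappa\rho K(F)-P(\rho)I,\qquad \sigma_2=(1-\kappa)\rho K(F),\\
\sigma=\sigma_1+\sigma_2,\qquad \Sigma=\bS(\nabla u)+\sigma,\qquad \EE=\tfrac12\rho|u|^2+e .
\end{gather*}
Thus in case (B) the elastic stress is treated as a source term. Since $\gamma>2$, \eqref{str1} gives
\begin{equation}\label{str3}
\sigma_1:G-\rho D\le C(1+|G|^2)(1+e),\qquad |\sigma_2|^2\le C\rho^2\le C(1+e).
\end{equation}
The assumptions on $\gamma$ and $s$ allow us to fix $\theta$ with
\begin{equation}\label{theta}
\tfrac13<\theta<\tfrac12,\qquad \theta\le\tfrac23-\tfrac1\gamma,\qquad \theta\le(s-1)\big(1-\tfrac1\gamma\big).
\end{equation}
We define $\eta$ and the conjugate exponents $p,q$ by
\begin{equation}\label{eta}
\eta=\frac{1-\theta}2,\quad \frac1p=\frac12+\eta,\quad \frac1q=\frac12-\eta,
\qquad\text{so that}\qquad \frac1{2\gamma}+\frac16\le\eta<\frac13 .
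\end{equation}
In particular $\|f\|_{L^q}\le\|f\|_{L^2}^{1-3\eta}\|f\|_{L^6}^{3\eta}$.

For $\ep>0$ we consider the regularized system
\begin{subequations}\label{app}
\begin{gather}
\rho_t+\dv(\rho w)=0,\\
(\rho u)_t+\dv(\rho u\otimes w)=\dv\big(\bS(\nabla u)+J_\ep\sigma\big),\label{appb}\\
F_t+w\cdot\nabla F=GF-R(F),
\end{gather}
\end{subequations}
where
\[
G=\nabla J_\ep u,\qquad \xi=P-J_\ep P,\qquad z=\nabla\Delta^{-1}\xi,\qquad w=J_\ep u+z .
\]
Without $z$ this is a regularization of Leray type. The extra velocity $z$ prevents the pressure from concentrating at scales below $\ep$.

We take $\ep=\ep_n\to0$ and smooth data with $\rho_{0,n}>0$ and $F_{0,n}\in\OO$ such that
\begin{equation}\label{datan}
\begin{gathered}
\rho_{0,n}\to\rho_0\ \text{in }L^\gamma,\qquad \sqrt{\rho_{0,n}}\,u_{0,n}\to\sqrt{\rho_0}\,u_0\ \text{in }L^2,\\
F_{0,n}\to F_0\ \text{a.e.},\qquad \rho_{0,n}W(F_{0,n})\to\rho_0W(F_0)\ \text{in }L^1 .
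\end{gathered}
\end{equation}
To obtain $F_{0,n}$, replace $F_0$ by a fixed $F_*\in\OO$ where $W(F_0)$ is large, and approximate the result by a function that is constant on small cubes. Then join these constants to $F_*$ within thin layers, using paths in $\OO$. Next approximate $u_0$ in $L^2(\rho_0\,dx)$. Finally choose $\rho_{0,n}$ sufficiently close to $\rho_0$. We omit the index $n$ for the rest of this section.

\subsection{A priori estimates}

We first solve the regularized problem.

\begin{lemma}\label{L21}
System \eqref{app} has a global classical solution with $\rho>0$ and $F\in\OO$, and
\begin{equation}\label{en}
\frac d{dt}\int\Big(\frac12\rho|u|^2+H+\rho W\Big)+\int\big(\bS(\nabla u):\nabla u+\rho D+P\xi\big)=0,\qquad \int P\xi\ge0 .
\end{equation}
For each $T$, uniformly in $n$,
\begin{equation}\label{b1}
\begin{gathered}
\|\rho|u|^2+\rho^\gamma+\rho W\|_{L^\infty L^1}+\|(u,w)\|_{L^2H^1}+\|\xi\|_{L^2L^2}+\|\rho D\|_{L^1L^1}\le C,\\
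\|z\|_{L^2L^2}\le C\ep,\qquad \|w-u\|_{L^2L^q}\le C\ep^{1-3\eta}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We have $\|w\|_{H^5}\le C_\ep(\|u\|_{L^2}+\|P\|_{H^4})$. The usual iteration of two linear transport equations and one linear parabolic system is therefore bounded in $H^4$ and contractive in $L^2$ for a short time. This gives a local solution. It satisfies
\begin{equation}\label{int}
H_t+\dv(Hw)=-P(\tr G+\xi),\qquad (\rho W)_t+\dv(\rho Ww)=\rho K:G-\rho D .
\end{equation}
Multiplying \eqref{appb} by $u$ and using the symmetry of $J_\ep$, we get the identity in \eqref{en}.

The symbol of $1-J_\ep$ at frequency $k$ lies between $0$ and $\min\{2,C\ep^2|k|^2\}$. Hence
\[
\|\nabla z\|_{L^2}^2=\|\xi\|_{L^2}^2\le2\int P\xi,\qquad \|z\|_{L^2}^2\le C\ep^2\int P\xi .
\]
The mean of $u$ is controlled by $(\int\rho)|\int u|\le|\int\rho u|+C\|\rho\|_{L^2}\|\nabla u\|_{L^2}$. These facts and interpolation give \eqref{b1} on the interval of existence.

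It remains to continue the solution for fixed $n$. Along the flow of $w$, the derivative of $\log\rho$ is $-\tr G-P+J_\ep P$. By \eqref{b1}, $G$ is bounded in $L^2L^\infty$ and $J_\ep P$ in $L^\infty L^\infty$. Thus on bounded time intervals $\rho$ is bounded above, and then also away from zero. By the observation after \eqref{str2}, $F$ stays in a compact subset of $\OO$.

Let $y=2+\|(\rho,F)\|_{H^4}$. Moser's inequalities, including the commutator bound
\[
\|[\nabla^4,w\cdot\nabla]f\|_{L^2}\le C\big(\|\nabla w\|_{L^\infty}\|f\|_{H^4}+\|f\|_{L^\infty}\|\nabla w\|_{H^4}\big),
\]
give $y'\le C(1+\|\nabla w\|_{L^\infty})y$. The logarithmic inequality of \cite{BKM} gives
\[
\|\nabla z\|_{L^\infty}\le C(1+\|\xi\|_{L^\infty})\log(2+\|\xi\|_{H^4})\le C\log y .
\]
Hence $y$ stays finite. So does $\|u\|_{H^4}$, by linear parabolic theory.
\end{proof}

The next lemma gives the integrability of the stress on which the whole argument depends.

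\begin{lemma}\label{L22}
The functions $P$ and $\rho K$ are bounded in $L^{1+\theta}(Q_T)$, and
\begin{equation}\label{Z}
Z:=|\nabla u|+\frac{e+|\Sigma|}{(1+e)^\eta}\quad\text{is bounded in }L^2(Q_T).
\end{equation}
Consequently $e$, $\EE$, $\sigma$ and $\Sigma$ are bounded in $L^2L^p$.
\end{lemma}

\begin{proof}
Let $\phi=\nabla\Delta^{-1}P^\theta$ and $\Pi=\|P\|_{L^{1+\theta}(Q_T)}$. Testing \eqref{appb} with $\phi$ gives
\begin{align*}
\Pi^{1+\theta}={}&\iint\xi P^\theta+\int_0^T\Big(\int P\Big)\Big(\int P^\theta\Big)+\Big[\int\rho u\cdot\phi\Big]_0^T-\iint\rho u\cdot\phi_t\\
&+\iint\big(\bS(\nabla u)-\rho u\otimes w+J_\ep(\rho K)\big):\nabla\phi .
\end{align*}
Both $P^\theta$ and $\nabla\phi$ are bounded in $L^\infty L^{1/\theta}\subset L^\infty L^2$. Moreover
\[
(P^\theta)_t=-\dv(P^\theta w)+(1-\gamma\theta)P^\theta\dv w ,
\]
so $\phi_t$ is bounded in $L^2L^k$ with $\frac1k=\theta+\frac16$. Since $\frac1\gamma+\frac13+\theta\le1$, all terms are bounded by \eqref{b1}, except the one containing $\rho K$.

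For that term, \eqref{str2} gives $\rho|K|\le C(\rho+\rho D)^{1/s}\rho^{1-1/s}$. By H\"older's inequality and the last condition in \eqref{theta},
\[
\|\rho K\|_{L^{1+\theta}(Q_T)}\le C\Pi^{(1-1/s)/\gamma}.
\]
Also $\|\nabla\phi\|_{L^{1+1/\theta}(Q_T)}\le C\Pi^\theta$. Thus $\Pi^{1+\theta}\le C+C\Pi^{\theta+(1-1/s)/\gamma}$, and $\Pi\le C$.

Next, $P=P^\eta P^{(1+\theta)/2}$. Since $1-\frac s2+\frac{s-1}{2\gamma}\le\eta$, \eqref{str2} also gives
\[
\rho(\kappa W+|K|)\le C(\rho+\kappa\rho W)^{1-\frac s2}\rho^{\frac{s-1}2}(\rho+\rho D)^{\frac12}\le C(1+e)^\eta(\rho+\rho D)^{\frac12}.
\]
This proves \eqref{Z}. As $e$ is bounded in $L^\infty L^1$, the $L^2L^p$ bounds for $e$, $\Sigma$ and $\sigma$ follow. For the kinetic energy, write $\rho|u|^2=\sqrt\rho\cdot\sqrt\rho|u|\cdot|u|$ and use \eqref{eta}.
\end{proof}

We now write the local balance laws in a form that survives the limit. Define
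\[
d=\bS(G):G+\tfrac12\xi^2+\rho D(F)+\sigma_2:G\ \ge\ -C\rho^2 .
\]

\begin{lemma}\label{L23}
There are $\RR_1,\RR_2,\RR_3$, tending to zero in $L^1(0,T;C^2(\T)^*)$ as $n\to\infty$, such that
\begin{equation}\label{bal}
\begin{gathered}
\rho_t+\dv(\rho u)=\RR_1,\qquad (\rho u)_t+\dv(\rho u\otimes u-\Sigma)=\RR_2,\\
\EE_t+\dv(\EE u-\Sigma^Tu)+d\le\RR_3 .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The first two statements follow from \eqref{b1} and Lemma \ref{L22}, with
\[
\RR_1=\dv(\rho(u-w)),\qquad \RR_2=\dv\big(\rho u\otimes(u-w)+J_\ep\sigma-\sigma\big).
\]
Let $g=\bS(\nabla u):\nabla u$. Jensen's inequality gives
\[
J_\ep g\ge\bS(G):G,\qquad P\xi+\tfrac12(J_\ep-1)(P^2)\ge\tfrac12\xi^2 .
\]
By \eqref{int} and the kinetic energy balance, the third statement therefore holds with
\[
\RR_3=\dv(\EE(u-w))+\big[u\cdot\dv J_\ep\sigma+\sigma:G-\dv(\sigma^Tu)\big]+(J_\ep-1)g+\tfrac12(J_\ep-1)(P^2).
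\]
The first term tends to zero by \eqref{b1} and Lemma \ref{L22}. The third does so because $g$ is bounded in $L^1(Q_T)$.

Let $\|\varphi\|_{C^2}\le1$. The pairing of the bracket with $\varphi$ equals
\[
\int\sigma:(1-J_\ep)(u\otimes\nabla\varphi)+\int\sigma:\big(\varphi J_\ep\nabla u-J_\ep(\varphi\nabla u)\big).
\]
The last factor is at most $C\ep J_\ep|\nabla u|$, and $J_\ep$ has norm $O(\ep^{-3\eta})$ from $L^2$ to $L^q$ and from $L^p$ to $L^2$. Hence the pairing is at most $C\ep^{1-3\eta}\|\sigma\|_{L^p}\|u\|_{H^1}$. The pairing of the fourth term is at most
\[
C\ep^2\|P\|_{L^2}^2\le C\ep^2\|\xi\|_{L^2}^2+C\ep^{2-6\eta}\|P\|_{L^p}^2 .
\]
Both bounds tend to zero in $L^1(0,T)$, because $\eta<\frac13$.
\end{proof}

\section{Energy inequality for the weak limits}

\subsection{Weak limits}

We pass to a subsequence, chosen diagonally so that it works for all $T$. We may assume that $u_n,w_n\rightharpoonup u$ in $L^2H^1$, and that $e_n\rightharpoonup\bar e$ and $\Sigma_n\rightharpoonup\bar\Sigma$ in $L^2L^p$. The equations and the compact embedding $L^{3/2}\subset H^{-1}$ give
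\begin{equation}\label{cw}
\rho_n\to\rho\ \text{in }C_w([0,T];L^\gamma),\qquad \rho_nu_n\to\rho u\ \text{in }C_w([0,T];L^{3/2}),
\end{equation}
and $\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u$. Expanding the square, we obtain $\iint\rho_n|u_n-u|^2\to0$. Now $\rho_n\to\rho$ in $C([0,T];W^{-1,3})$, and $|u_n-u|^2$ is bounded in $L^1(0,T;W^{1,3/2})$. Therefore
\begin{equation}\label{su}
\iint\rho|u_n-u|^2\to0 .
\end{equation}
The limits satisfy, with the prescribed data,
\begin{equation}\label{limeq}
\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)=\dv\bar\Sigma .
\end{equation}
The function $(e,\Sigma)\mapsto(e+|\Sigma|)^2/(1+e)^{2\eta}$ is convex. Hence the function $Z$ formed from $(u,\bar e,\bar\Sigma)$ as in \eqref{Z} belongs to $L^2(Q_T)$. Convexity also gives $H(\rho)\le\bar e$.

For bounded $f,f_0$ and $h\in L^1(Q_T)$, we say that \emph{$\dot f\le h$ with initial value $f_0$} if
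\begin{equation}\label{dot}
-\iint f\big(\varphi_t+\dv(\varphi u)\big)-\int f_0\varphi(0)\le\iint h\varphi
\end{equation}
for all nonnegative $\varphi\in C_c^\infty([0,T)\times\T)$. We write $\dot f=h$ if equality holds. Since $\rho\in L^2(Q_T)$ and $u\in L^2H^1$, the DiPerna--Lions theory \cite{DL,L} applies. It gives $\rho\in C([0,T];L^1)$. It also shows that if $b\in C^1([0,\infty))$ and $b(z)$, $zb'(z)$ are bounded, then $f=b(\rho)$ satisfies $\dot f=-\rho b'(\rho)\dv u$ with initial value $b(\rho_0)$.

Let $\hat\OO=\OO\cup\{\infty\}$ be the one-point compactification of $\OO$. Let $\nu_{t,x}$ be the Young measure \cite{Ba} generated by $(\rho_n,F_n,G_n,\xi_n)$ on $[0,\infty)\times\hat\OO\times\mathbb R^{3\times3}\times\mathbb R$. We denote its variables by $(\varrho,A,G,\xi)$, put $U=(\varrho,A)$, and write $\av\cdot$ for integration against $\nu_{t,x}$. By \eqref{b1} and \eqref{str2},
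\[
\iint_{\{W(F_n)>k\}}\rho_n\le\frac Ck,\qquad \iint_{\{W(F_n)>k\}}\rho_n(\kappa W+|K|)(F_n)\le Ck^{\frac1s-1}.
\]
The first bound shows that $\nu_{t,x}\{\varrho>0,\ A=\infty\}=0$. We set $\varrho W=\varrho D=0$ and $\varrho K=0$ when $\varrho=0$. The second bound, Lemma \ref{L22} and \eqref{b1} then identify the weak limits:
\begin{equation}\label{bary}
\av\varrho=\rho,\quad \av G=\nabla u,\quad \av\xi=0,\quad \av e=\bar e,\quad \bS(\nabla u)+\av\sigma=\bar\Sigma .
\end{equation}
The function $d$ is lower semicontinuous at $\nu_{t,x}$-almost every point, and the negative parts of $d_n$ are equi-integrable. Hence $\av d\in L^1(Q_T)$, and
\begin{equation}\label{lsc}
\liminf_{n\to\infty}\iint\Theta_nd_n\ge\iint\Theta\av d
\end{equation}
whenever $0\le\Theta_n\le C$ and $\Theta_n\to\Theta$ in measure.

Along the flow of $w_n$, the pair $(\rho_n,F_n)$ moves with the vector field
\[
\mathcal V(U,G,\xi)=\big(-\varrho(\tr G+\xi),\ GA-R(A)\big).
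\]
This gives an evolution equation for the Young measure.

\begin{lemma}\label{L31}
Let $\phi$ be the sum of a constant and a function in $C^1_c((0,\infty)\times\OO)$. Then $f=\av\phi$ satisfies
\[
\dot f=\big\langle\nabla_U\phi\cdot\mathcal V+\phi\,\big(\tr(G-\nabla u)+\xi\big)\big\rangle
\]
with initial value $\phi(\rho_0,F_0)$.
\end{lemma}

\begin{proof}
For constants this follows from \eqref{bary}. If $\phi$ has compact support, then $\phi_n=\phi(\rho_n,F_n)$ satisfies
\[
\partial_t\phi_n+\dv(\phi_nw_n)=(\nabla_U\phi\cdot\mathcal V)(\rho_n,F_n,G_n,\xi_n)+\phi_n(\tr G_n+\xi_n).
\]
The right side is bounded in $L^2(Q_T)$, so its weak limit is given by $\nu$. Also $\phi_n\to\av\phi$ in $C([0,T];H^{-1})$, and hence $\phi_nw_n\rightharpoonup\av\phi u$. The initial value comes from \eqref{datan}.
\end{proof}

\subsection{The energy in a moving frame}

Lemma \ref{L31} says nothing about energy arriving from large values of $U$. For this we use the third law in \eqref{bal}. Let $0<r<\frac18$, and write
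\[
[f]_k(x)=\Big(\frac1{|B_r|}\int_{B_r(x)}|f|^k\Big)^{1/k},\qquad\text{so that}\qquad \|[f]_2\|_{L^2}=\|f\|_{L^2}.
\]
For a vector $c$ put $\EE_c=\frac12\rho|u-c|^2+e$. Where $J_r\rho>0$, define
\begin{equation}\label{vE}
v=\frac{J_r(\rho u)}{J_r\rho},\qquad E=\min_cJ_r\EE_c=J_r\EE-\frac12|v|^2J_r\rho .
\end{equation}
The minimum is attained at $c=v$. We use these definitions for the approximate solutions, writing $v_n,E_n$, and also for the limit, with $\bar e$ in place of $e$. Inside $[\,\cdot\,]_k(x)$ and inside integrals in $y$, the vector $v=v(t,x)$ is held fixed.

The following estimate is the key to the argument. It bounds the energy flux wherever the averaged energy itself is bounded.

\begin{lemma}\label{L32}
Let $N\ge1$. For almost every $t$, at each point where $J_r\rho\ge1/N$ and $E\le N$, we have $[u-v]_6\le C_Nr[Z]_2$ and
\begin{equation}\label{key}
\int|\nabla j_r(x-y)|\,(\EE_v+|\Sigma|)(y)\,|f(y)|\,dy\le\frac{C_N}r[Z]_2[f]_q
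\end{equation}
for all $f$. This holds for the approximate solutions and for the limit, with $C_N$ independent of $n$ and $r$.
\end{lemma}

\begin{proof}
Let $\tilde j(y)=j((x-y)/r)$. The assumption $E\le N$ gives $[\tilde j(1+\EE_v)]_1\le C_N$, and in particular $[\tilde j\rho^\gamma]_1\le C_N$. Let $u_B$ be the mean of $u$ on $B_r(x)$. Then
\[
|v-u_B|\le CN[\tilde j\rho|u-u_B|]_1\le C_N[u-u_B]_6 .
\]
The Sobolev--Poincar\'e inequality now gives the first claim.

Use \eqref{ker} with $m=\eta$. The contribution of $e+|\Sigma|$ to \eqref{key} is at most
\[
\frac Cr\big[(\tilde j(1+e))^\eta Z|f|\big]_1\le\frac{C_N}r[Z]_2[f]_q ,
\]
since $\eta+\frac12+\frac1q=1$. Now use \eqref{ker} with $m=\frac12+\frac1{2\gamma}$. The kinetic contribution is at most
\[
\frac Cr\big[(\tilde j\rho^\gamma)^{\frac1{2\gamma}}(\tilde j\rho|u-v|^2)^{\frac12}|u-v||f|\big]_1\le\frac{C_N}r[u-v]_6[f]_q ,
\]
since $\frac1{2\gamma}+\frac12+\frac16+\frac1q\le1$ by \eqref{eta}. The first claim finishes the proof.
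\end{proof}

We do not know that $u_n$ converges strongly in the vacuum. The next lemma shows that this causes only a small error in balls that contain little vacuum.

\begin{lemma}\label{L33}
Let $\omega=\chi(N\rho/2)$ and $\Omega=\{(t,x)\in Q_T:J_{2r}\omega\le\delta\}$. If $\delta>0$ is smaller than an absolute constant, then
\[
\limsup_{n\to\infty}\big\|[u_n-u]_q\big\|_{L^2(\Omega)}\le Cr\delta^{\frac13-\eta},
\]
with $C$ independent of $r$ and $\delta$.
\end{lemma}

\begin{proof}
Put $\tilde u=u_n-u$. For $(t,x)\in\Omega$, the set $\{\rho(t)\le1/N\}$ occupies a fraction at most $C\delta$ of $B_r(x)$. Hence
\[
[\tilde u]_2\le\sqrt N[\sqrt\rho\,\tilde u]_2+C\delta^{1/3}[\tilde u]_6,\qquad [\tilde u]_6\le C[\tilde u]_2+Cr[\nabla\tilde u]_2 .
\]
For small $\delta$, \eqref{su} and \eqref{b1} therefore give
\[
\limsup\|[\tilde u]_2\|_{L^2(\Omega)}\le Cr\delta^{1/3},\qquad \limsup\|[\tilde u]_6\|_{L^2(\Omega)}\le Cr .
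\]
The claim follows by interpolation.
\end{proof}

We can now prove the renormalized inequality for the internal energy. Define
\begin{equation}\label{Lam}
\Lambda=\bar\Sigma:\nabla u-\bar e\,\dv u-\av d .
\end{equation}
Since $Z\in L^2(Q_T)$, this function is integrable on each set $\{\bar e\le N\}$.

\begin{lemma}\label{L34}
Let $0\le b\in C^1_c((0,\infty))$. Let $\beta\in C^1([0,\infty))$ be nondecreasing and constant for large arguments. Then $f=b(\rho)\beta(\bar e)$ satisfies
\[
\dot f\le b(\rho)\beta'(\bar e)\Lambda-\rho b'(\rho)\beta(\bar e)\dv u
\]
with initial value $b(\rho_0)\beta(e_0)$, where $e_0=e(\rho_0,F_0)$.
\end{lemma}

\begin{proof}
Choose $N$ such that $\beta'=0$ on $[N,\infty)$ and $\supp b\subset(2/N,\infty)$.

\emph{Step 1. The inequality for $E_n$.} For constant $c$, Lemma \ref{L23} gives
\[
\partial_t\EE_{n,c}+\dv\big(\EE_{n,c}u_n-\Sigma_n^T(u_n-c)\big)+d_n\le\RR_3-c\cdot\RR_2+\tfrac12|c|^2\RR_1 .
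\]
We apply $J_r$ and then set $c=v_n(t,x)$. As $v_n$ is the minimizer in \eqref{vE}, its derivatives do not contribute to those of $E_n$. With $V=J_ru$, formed from the limit velocity, we get
\begin{equation}\label{En}
\partial_tE_n+V\cdot\nabla E_n+J_rd_n\le\Phi_n+J_r\RR_3-v_n\cdot J_r\RR_2+\tfrac12|v_n|^2J_r\RR_1 ,
\end{equation}
where
\[
\Phi_n(t,x)=\int\nabla j_r(x-y)\cdot\Big\{\Sigma_n^T(y)\big(u_n(y)-v_n(x)\big)-\EE_{n,v_n(x)}(y)\big(u_n(y)-V(x)\big)\Big\}dy .
\]
Let $\Phi$ be the same expression formed from $(\rho,u,\bar e,\bar\Sigma)$. For a test function $\varphi\ge0$ as in \eqref{dot}, put
\[
\psi=\varphi\;b(J_r\rho)\,\chi\big(J_{2r}\omega/\delta\big),
\]
with $\omega$ as in Lemma \ref{L33}. We multiply \eqref{En} by $\psi\beta'(E_n)$ and integrate.

\emph{Step 2. The limit $n\to\infty$.} By \eqref{cw}, on $\supp\psi$ we have $v_n\to v$ uniformly and $J_r\rho_n\ge1/N$ for large $n$. So the remainders in \eqref{En} disappear in the limit.

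The functions $J_r\EE_n$ and $\nabla J_r\EE_n$ are uniformly bounded. By \eqref{bal}, $(\partial_tJ_r\EE_n)_+$ is bounded in $L^1(Q_T)$. Thus $J_r\EE_n$ is bounded in $BV(Q_T)$, and $E_n\to E$ in measure on $\supp\psi$. By \eqref{datan}, $E_n(0)$ converges on $\supp\psi(0)$ to the function $E^0$ formed from the initial data as in \eqref{vE}.

Write $\Phi_n=\Phi_n'+\Phi_n''$, where
\[
\Phi_n'=\int\nabla j_r(x-y)\cdot\Big\{\Sigma_n^T(y)\big(u(y)-v(x)\big)-\EE_{n,v_n(x)}(y)\big(u(y)-V(x)\big)\Big\}dy .
\]
The sequences $\Sigma_n,\EE_n,\rho_nu_n,\rho_n$ converge weakly in $L^2L^p$, and $u\in L^2L^q$. Hence $\Phi_n'\rightharpoonup\Phi$ weakly in $L^1(\supp\psi)$, and $\iint\psi\beta'(E_n)\Phi_n'\to\iint\psi\beta'(E)\Phi$. Where $\psi\beta'(E_n)\ne0$, Lemma \ref{L32} gives
\[
|\Phi_n''|\le\frac{C_N}r[Z_n]_2\big([u_n-u]_q+|v_n-v|\big).
\]
We estimate this term by \eqref{Z} and Lemma \ref{L33}. For the dissipation we use \eqref{lsc} with $\Theta_n=J_r(\psi\beta'(E_n))$. The result is
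\begin{equation}\label{Er}
-\iint\beta(E)\big(\psi_t+\dv(\psi V)\big)-\int\beta(E^0)\psi(0)\le\iint\psi\beta'(E)\big(\Phi-J_r\av d\big)+C\delta^{\frac13-\eta},
\end{equation}
where $C$ does not depend on $r$ or $\delta$.

\emph{Step 3. The limit $r\to0$.} An $H^1$ function on a three-dimensional domain is differentiable in the $L^6$ sense at almost every point \cite[Section 6.1]{EG}. That is,
\[
[u-u(x)-\nabla u(x)(\cdot-x)]_6(x)=o(r).
\]
Consider such a point at which $\rho>0$. We may assume that it is also a Lebesgue point of $\rho$ in $L^\gamma$, and of $\bar e$ and $\bar\Sigma$ in $L^p$. Since $j$ is even, $v=u(x)+o(r)$ and $V=u(x)+o(r)$. The kinetic parts of $E$ and $\Phi$ are then $O(r^2)$. Moreover $\int\partial_ij_r(x-y)(y-x)_k\,dy=\delta_{ik}$. It follows that
\[
E\to\bar e,\qquad \Phi\to\bar\Sigma:\nabla u-\bar e\,\dv u\qquad\text{a.e. on }\{\rho>0\}.
\]
Likewise $E^0\to e_0$ almost everywhere on $\{\rho_0>0\}$. At almost every point of $\{\rho=0\}$, both $b(J_r\rho)$ and $b'(J_r\rho)$ vanish for small $r$. Since $\omega=0$ where $\rho\in\supp b$, we have $\psi\to\varphi b(\rho)$ almost everywhere. The same holds at $t=0$.

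Lemma \ref{L32} and the bound $[u-V(x)]_6\le Cr[\nabla u]_2$ give $\psi\beta'(E)|\Phi|\le C[Z]_2^2$. This majorant converges in $L^1(Q_T)$, and so does $J_r\av d$. By the generalized dominated convergence theorem, the integral on the right of \eqref{Er} tends to $\iint\varphi b(\rho)\beta'(\bar e)\Lambda$.

The same argument applies to
\[
(\partial_t+V\cdot\nabla)J_r\rho=-\int\nabla j_r(x-y)\cdot(u(y)-V(x))\rho(y)\,dy,
\]
with the majorant $C[\rho]_2[\nabla u]_2$. This expression therefore tends to $-\rho\dv u$ in $L^1(Q_T)$. Similarly, $(\partial_t+V\cdot\nabla)J_{2r}\omega\to\dot\omega$ in $L^1(Q_T)$. Since $b(\rho)\chi'(\omega/\delta)=0$, we conclude that
\[
\psi_t+\dv(\psi V)\to b(\rho)\big(\varphi_t+\dv(\varphi u)\big)-\varphi\rho b'(\rho)\dv u\qquad\text{in }L^1(Q_T).
\]
We let $r\to0$ in \eqref{Er}, and then $\delta\to0$. This proves the lemma.
\end{proof}

\section{Global existence}

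\subsection{Particle paths}

Fix Borel representatives of all functions. We use the superposition principle \cite[Theorem 8.2.1]{AGS}. It applies to any nonnegative, weakly continuous solution $\rho$ of the continuity equation with $\iint\rho|u|^2<\infty$. It provides a finite measure $\pi$ on the absolutely continuous solutions $X:[0,T]\to\T$ of $X'=u(t,X)$ such that
\begin{equation}\label{sup}
\int g(X(t))\,d\pi(X)=\int g\,\rho(t)\qquad\text{for all }t\text{ and all Borel }g\ge0 .
\end{equation}
The words ``almost every path'' refer to $\pi$. By \eqref{sup}, almost every path meets a given null subset of $Q_T$ only for a null set of times.

\begin{lemma}\label{L41}
For almost every path and almost every $t$,
\begin{equation}\label{rhoX}
\rho(t,X(t))=\rho_0(X(0))\exp\Big(-\int_0^t\dv u(\tau,X(\tau))\,d\tau\Big),\qquad 0<\rho_0(X(0))<\infty .
\end{equation}
Each $h\in L^1(Q_T)$ is integrable along almost every path. If $\dot f\le h$ with initial value $f_0$, then for almost every path and almost every $t$,
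\begin{equation}\label{path}
f(t,X(t))\le f_0(X(0))+\int_0^th(\tau,X(\tau))\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\varphi\in C^1_c([0,T))$. By approximation we may use $\varphi(t)j_r(X(t)-x)$ in \eqref{dot}. This gives
\[
-\int_0^T\varphi'\,J_rf(t,X(t))\,dt-\varphi(0)J_rf_0(X(0))\le\int_0^T\varphi\,(J_rh+c_r)(t,X(t))\,dt ,
\]
where
\[
c_r=J_r(f\dv u)-\int\nabla j_r(x-y)\cdot(u(y)-u(x))f(y)\,dy .
\]
The commutator lemma \cite[Lemma II.1]{DL} shows that $c_r\to0$ in $L^1L^{3/2}$.

Suppose first that $h\in L^2(Q_T)$. Since $\rho\in L^\infty L^3$, \eqref{sup} allows us to pass to the limit on almost every path, along a subsequence of $r$. This proves \eqref{path} in that case. We apply it to $\pm f$, where $f=\rho/(1+\rho)$ satisfies $\dot f=-f(1-f)\dv u$. Solving the resulting ordinary differential equation gives \eqref{rhoX}.

Let $\Gamma_k$ be the set of paths on which $\rho(t,X(t))\le k$ for almost every $t$. By \eqref{rhoX}, the union of the $\Gamma_k$ has full measure. By \eqref{sup},
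\[
\int_{\Gamma_k}\int_0^T|g(t,X(t))|\,dt\,d\pi\le k\|g\|_{L^1(Q_T)}.
\]
This proves the integrability statement. It also allows the same passage to the limit when $h$ is merely integrable.
\end{proof}

\subsection{Strong convergence}

The next lemma excludes oscillations of the density and of the deformation gradient.

\begin{lemma}\label{L42}
For a path $X$, put $L(t)=\nabla u(t,X(t))$. Let $U_*=(\rho_*,F_*)$ solve
\[
U_*'=\mathcal V(U_*,L,0),\qquad U_*(0)=(\rho_0,F_0)(X(0)).
\]
For almost every path, $U_*$ exists on $[0,T]$, and for almost every $t$ the measure $\nu_{t,X(t)}$ is concentrated on $\{U=U_*(t)\}$.
\end{lemma}

\begin{proof}
All test functions below can be taken from fixed countable families. We may therefore work on one path on which Lemma \ref{L41} applies to all of them. Constants may depend on this path. Differential inequalities are meant in the integrated form \eqref{path}.

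We have $L\in L^2(0,T)$. Hence $U_*$ exists and stays in a compact subset of $(0,\infty)\times\OO$. By \eqref{rhoX}, $\rho_*(t)=\rho(t,X(t))$ for almost every $t$. Put
\[
m(t)=1+|L(t)|^2\in L^1(0,T),\qquad \Xi=|G-L|+|\xi| .
\]

\emph{Step 1. Removing the renormalization.} By \eqref{bary}, $\av{\bS(G):G}-\bS(L):L=\av{\bS(G-L):(G-L)}$. Thus \eqref{Lam} gives, with some $c_1>0$,
\begin{equation}\label{Lb}
\Lambda\le-c_1\av{\Xi^2}-\bar e\tr L+\av{\sigma_1:L-\varrho D}-\av{\sigma_2:(G-L)} .
\end{equation}
By \eqref{str3} and Young's inequality, $\Lambda\le Cm(1+\bar e)$.

In Lemma \ref{L34}, take $b=1$ near the range of $\rho_*$, and take $\beta(0)=0$, $\beta'(z)=\chi(z/k)/(1+z)$. Letting $k\to\infty$, we find that $\log(1+\bar e)$ is essentially bounded on the path. We may then take $\beta$ equal to the identity on the essential range of $\bar e$ and at $e_0$. This yields
\begin{equation}\label{ebar}
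\frac{d\bar e}{dt}\le\Lambda,\qquad\text{with initial value }e(U_*(0)).
\end{equation}

\emph{Step 2. Bounded deviations.} Choose $\zeta\in C_c^\infty((0,\infty)\times\OO)$ with $0\le\zeta\le1$ and $\zeta=1$ near the range of $U_*$. Define
\[
g(t,U)=\zeta(U)|U-U_*(t)|^2+1-\zeta(U),\qquad M(t)=\av g,\qquad Y(t)=\av{(1-\zeta)e}.
\]
Thus $M$ measures the distance from $U_*$, and $Y$ measures the energy far from $U_*$. Both have initial value zero. The function $g$ is bounded, and $g\ge c>0$ on $\supp\nabla\zeta$. On $\supp\zeta$ we have
\[
|\mathcal V|\le C(m+\Xi),\qquad |\mathcal V-U_*'|\le Cm|U-U_*|+C\Xi .
\]
Now $g$ is a linear combination of $1$, $\zeta$, $\zeta U$ and $\zeta|U|^2$ with absolutely continuous coefficients. Lemma \ref{L31} therefore gives
\begin{align}
M'&=\big\langle2\zeta(U-U_*)\cdot(\mathcal V-U_*')+(|U-U_*|^2-1)\nabla\zeta\cdot\mathcal V+g\,(\tr(G-L)+\xi)\big\rangle\notag\\
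&\le CmM+CM^{1/2}\av{\Xi^2}^{1/2}.\label{M}
\end{align}

\emph{Step 3. Large deviations.} Since $e-\varrho\,\partial_\varrho e=-P$, Lemma \ref{L31} with $\phi=\zeta e$ reads
\[
\frac d{dt}\av{\zeta e}=-\av{\zeta e}\tr L+\av{\zeta(\sigma_1:G-P\xi-\varrho D)}+\av{e\nabla\zeta\cdot\mathcal V}.
\]
We subtract this from \eqref{ebar} and use \eqref{Lb}:
\begin{align*}
Y'+c_1\av{\Xi^2}\le{}&-Y\tr L+\av{(1-\zeta)(\sigma_1:L-\varrho D)}-\av{e\nabla\zeta\cdot\mathcal V}\\
&-\av{(\zeta\sigma_1+\sigma_2):(G-L)}+\av{\zeta P\xi}.
\end{align*}
By \eqref{str3}, the first two terms on the right are at most $Cm(M+Y)$. The third is at most $CmM+CM^{1/2}\av{\Xi^2}^{1/2}$.

In the last two terms, $G-L$ and $\xi$ have mean zero. We may therefore subtract $\sigma(U_*)$ and $P(\rho_*)$ from their coefficients. Note that
\[
\zeta\sigma_1+\sigma_2-\sigma(U_*)=\zeta\,(\sigma-\sigma(U_*))+(1-\zeta)(\sigma_2-\sigma(U_*)).
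\]
Since $\sigma$ and $P$ are Lipschitz on $\supp\zeta$, \eqref{str3} gives
\[
|\zeta\sigma_1+\sigma_2-\sigma(U_*)|^2+|\zeta P-P(\rho_*)|^2\le C\big(g+(1-\zeta)e\big).
\]
Altogether,
\begin{equation}\label{Y}
Y'+c_1\av{\Xi^2}\le Cm(M+Y)+C(M+Y)^{1/2}\av{\Xi^2}^{1/2}.
\end{equation}

Adding \eqref{M} and \eqref{Y} and using Young's inequality, we obtain
\[
(M+Y)(t)\le C\int_0^tm\,(M+Y)\,d\tau\qquad\text{for a.e. }t .
\]
Since $M+Y$ is essentially bounded, Gronwall's lemma gives $M=0$. The function $g$ vanishes only at $U=U_*$, so the lemma follows.
\end{proof}

We can now prove the existence part of Theorem \ref{main}. By Lemma \ref{L42} and \eqref{sup}, for almost every $(t,x)$ with $\rho>0$ the $U$-marginal of $\nu_{t,x}$ is a Dirac mass at a point $(\rho,F)\in(0,\infty)\times\OO$. This defines a measurable function $F$, independently of $T$. On $\{\rho=0\}$ we have $\varrho=0$ $\nu_{t,x}$-almost surely, and there we give $F$ any fixed value in $\OO$. Thus $\rho_n\to\rho$ in measure, and $F_n\to F$ in measure on $\{\rho>0\}$. By \eqref{bary},
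\[
\bar e=e(\rho,F),\qquad \bar\Sigma=\bS(\nabla u)+\rho K(F)-P(\rho)I .
\]
So \eqref{limeq} is \eqref{sysa}--\eqref{sysb}. The inequality \eqref{EI} follows from \eqref{en} and \eqref{datan} by lower semicontinuity.

By Lemma \ref{L42}, $F(t,X(t))=F_*(t)$ for almost every $t$ on almost every path. This is the asserted ordinary differential equation. For a test function $\varphi$, we differentiate $\varphi(t,X(t))\phi(F_*(t))$ and integrate with respect to $t$ and $\pi$. By \eqref{sup}, this gives \eqref{renF} for every $\phi\in C^1(\OO)$ for which all its terms are integrable. In Examples 1--3 we have
\[
|F|^2\le C(1+W),\qquad |F|^4+|R|\le C(1+D),\qquad \rho^2|F|^2\le\rho^3+\rho|F|^4 .
\]
Hence $\phi(F)=F$ is admissible there. The existence proof is complete.

\begin{remark}\label{hooke}
For the unmodified Hookean system, \eqref{str1} and \eqref{str3} hold with $\kappa=1$ and $D=0$. The lower bound on $D$ in \eqref{str2} was used only to supply a majorant that is bounded in $L^1(Q_T)$. With $s=\frac32$, the function $\rho_n|F_n|^3$ can play this role. So for $\gamma>3$ the proof would give a global weak solution of that system if $\iint\rho_n|F_n|^3$ were bounded for each $T$. We do not prove such a bound.
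\end{remark}

\section{Convergence rate of the solution}

In this section we assume (A) and \eqref{coer}, and prove \eqref{decay}. All constants are independent of time. Mass and momentum are conserved. After a Galilean transformation we may assume that $u_\infty=0$. Then $\int\rho u=0$, and the bound for $\rho$ in $L^\gamma$ gives $\|u\|_{L^6}\le C\|\nabla u\|_{L^2}$. Put $\tilde\rho=\rho-\rho_\infty$ and
\begin{gather*}
\mathcal H=\int\Big(\frac12\rho|u|^2+H(\rho)-H(\rho_\infty)-H'(\rho_\infty)\tilde\rho+\rho W\Big),\\
\mathcal D=\int\big(\mu|\nabla u|^2+\rho D\big),\qquad \mathcal N=\int\big(P(\rho)-P(\rho_\infty)\big)\tilde\rho .
\end{gather*}
The quantity $\mathcal H$ is comparable to the left side of \eqref{decay}, and $\mathcal N\ge c\int(\tilde\rho^2+|\tilde\rho|^{\gamma+1})$. By \eqref{coer},
\begin{equation}\label{HD}
\mathcal H\le C(\mathcal D+\mathcal N).
\end{equation}
Since $\kappa=1$, the total energy densities $\EE_n$ converge weakly to $\frac12\rho|u|^2+H(\rho)+\rho W(F)$. Hence \eqref{en} gives
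\begin{equation}\label{Hd}
\mathcal H'+\mathcal D\le0
\end{equation}
against nonnegative test functions on $[0,\infty)$, with the initial value given by the data.

To recover dissipation of the density, let $\phi=\nabla\Delta^{-1}\tilde\rho$ and $\mathcal I=\int\rho u\cdot\phi$. Then $\phi_t=-\nabla\Delta^{-1}\dv(\rho u)\in L^2(Q_T)$ and $\nabla\phi\in L^\infty L^3\cap L^{\gamma(1+\theta)}(Q_T)$. Since $\sigma\in L^{1+\theta}(Q_T)$ and $\gamma\theta>1$, we may test \eqref{sysb} with $\phi$. This gives
\[
\mathcal I'=\mathcal N+\int\rho u\cdot\phi_t+\int\big(\rho u\otimes u-\bS(\nabla u)-\rho K\big):\nabla\phi .
\]
The two inertial terms are bounded in absolute value by $C\|\rho\|_{L^3}^2\|u\|_{L^6}^2\le C\mathcal D$. The viscous term is at most $C(\mathcal D\mathcal N)^{1/2}$. For the elastic term, \eqref{coer} gives
\[
\int\rho|K||\nabla\phi|\le C\mathcal D^{1/2}\big(\rho_\infty\|\nabla\phi\|_{L^2}^2+\|\tilde\rho\|_{L^3}\|\nabla\phi\|_{L^3}^2\big)^{1/2}\le C(\mathcal D\mathcal N)^{1/2}.
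\]
Therefore $\mathcal I'\ge\frac12\mathcal N-C\mathcal D$. Moreover
\[
|\mathcal I|\le\|\sqrt\rho\,u\|_{L^2}\|\rho\|_{L^{3/2}}^{1/2}\|\phi\|_{L^6}\le C\mathcal H .
\]
For small $\delta>0$, the functional $\mathcal H-\delta\mathcal I$ is thus comparable to $\mathcal H$. By \eqref{HD} and \eqref{Hd} it satisfies
\[
(\mathcal H-\delta\mathcal I)'+c\,(\mathcal H-\delta\mathcal I)\le0 .
\]
This gives \eqref{decay} and completes the proof of Theorem \ref{main}.

\end{document}
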